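\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Kb}{\overline K}
\newcommand{\Lb}{\overline L}
\newcommand{\tv}{\tilde v}

\begin{document}

\title[On Igusa's integrability theorem in positive characteristic]
{On Igusa's integrability theorem\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over a local field of positive characteristic, $|f|^{-s}$ is locally integrable whenever $s$ is smaller than the log canonical threshold of the polynomial $f$. In characteristic zero this is a theorem of Igusa, whose proof needs resolution of singularities. Our argument is elementary, works in every dimension and every characteristic, and applies to volume forms on singular varieties.
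\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In his work on local zeta functions \cite{Igusa}, Igusa showed that the number of solutions of a polynomial congruence is governed by an invariant of singularities. Let $K$ be a nonarchimedean local field with ring of integers $\OO$, uniformiser $t$ and residue field ${\mathbb F}_q$. For a nonzero $f\in\OO[x_1,\ldots,x_n]$, consider
\[
N_m(f) \ := \ \#\{x\in[\OO/t^m\OO]^n : f(x)\equiv 0 \ {\rm mod}\ t^m\}.
\]
When $K$ has characteristic zero, we have
\begin{equation}\label{igusa}
\int_{\OO^n}|f(x)|^{-s}\,dx \ < \ \infty \qquad {\rm and} \qquad N_m(f)\ \le\ C\,q^{m(n-s)}
\end{equation}
for every $s<\lct(f)$. Here $\lct(f)$ is the {\it log canonical threshold} of $f$, whose definition is given in Section \ref{definitions}.

The proof of \eqref{igusa} is a change of variables in a resolution of singularities. The threshold $\lct(f)$ makes sense in any characteristic, but resolutions are not known to exist in characteristic $p$. This leaves the following problem: {\it does \eqref{igusa} hold when $K={\mathbb F}_q((t))$?}

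The answer is known to be yes where a resolution or a substitute is available. This covers the case $n\le 3$, by Cossart and Piltant \cite{CP}, and polynomials which are nondegenerate for their Newton polyhedra, by Z\'u\~niga-Galindo \cite{ZG}. It also covers a fixed $f\in{\mathbb Z}[x_1,\ldots,x_n]$ and all $p$ outside a finite set depending on $f$; see \cite{Denef}, and \cite{CGH}, \cite{Nguyen} for uniform results in large characteristic. For general $f$ and $K$, the best result that we know is due to Glazer and Hendel \cite{GH}. They proved that the integral converges for some $s>0$, with a bound depending only on $n$ and the degree. When $f$ has degree $d$ and coefficients in ${\mathbb F}_q$, one can also combine B\'ezout's theorem with the description of $\lct(f)$ by jet schemes \cite{Zhu}, but this reaches only $s<\lct(f)-\log d/\log q$.

We answer the question in full. From now on $K={\mathbb F}_q((t))$ has characteristic $p$, with no restriction on $p$ or $q$. It costs nothing to allow ideals and singular ambient spaces. Let $X$ be an affine, geometrically integral variety of dimension $n\ge1$ over $K$. Let $\fa=(f_1,\ldots,f_\ell)$ be an ideal of $K[X]$, with each $f_i\ne0$, such that $U=X\setminus V(\fa)$ is smooth, and set $|\fa|=\max_i|f_i|$. Finally let $\omega$ be a nonzero regular $n$-form on $U$ and let $x_0\in X(K)$. To these data we attach the threshold $\lct_{x_0}(\omega,\fa)$, computed over the algebraic closure $\Kb$.

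\begin{theorem}\label{main}
(a) If $s<\lct_{x_0}(\omega,\fa)$, then there is a neighbourhood $B$ of $x_0$ in $X(K)$ such that
\begin{equation}\label{main-integral}
\int_{B\cap U(K)}|\fa|^{-s}\,|\omega| \ < \ \infty.
\end{equation}

(b) If $s>\lct_{x_0}(\omega,\fa)$, then there is a finite extension $K'$ of $K$ such that the corresponding integral diverges over every neighbourhood of $x_0$ in $X(K')$.
\end{theorem}

The new part is (a). Part (b) is the usual computation, and it shows that the range in (a) is sharp. Taking $X={\mathbb A}^n$ and $\omega=dx_1\wedge\cdots\wedge dx_n$ gives the following.

\begin{corollary}\label{congruences}
The bounds \eqref{igusa} hold over $K={\mathbb F}_q((t))$ for every $s<\lct(f)$. More generally, for any nonzero ideal $\fa\subset K[x_1,\ldots,x_n]$ and $s<\lct(\fa)$,
\begin{equation}\label{sublevel-lct}
\bigl|\{x\in\OO^n: |\fa(x)|\le q^{-m}\}\bigr| \ \le \ C\,q^{-sm}, \qquad m\ge0.
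\end{equation}
\end{corollary}

In particular Igusa's zeta function $\int_{\OO^n}|f|^z dx$ is holomorphic for ${\rm Re}\,z>-\lct(f)$. We do not obtain its rationality, or any continuation beyond its abscissa of convergence.

We give two further consequences. In characteristic zero, results of this kind are due to Aizenbud and Avni \cite{AA}.

\begin{corollary}\label{volume}
Suppose that $X_{\Kb}$ is Gorenstein and strongly $F$-regular and that $\omega$ generates the canonical module of $X$. Then the smooth points of any compact subset of $X(K)$ have finite measure with respect to $|\omega|$.
\end{corollary}

\begin{corollary}\label{push}
Let $\phi=(\phi_1,\ldots,\phi_r):K^n\to K^r$ be a polynomial map whose Jacobian matrix has rank $r$ somewhere. Suppose that for each $z\in\Kb^n$, the polynomial
\begin{equation}\label{fedder}
\prod_{l=1}^r\bigl(\phi_l(z+u)-\phi_l(z)\bigr)^{p-1}
\end{equation}
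contains a monomial $u^a$ with $a_i<p$ for all $i$. Then $\phi$ pushes the Haar measure of any ball forward to a measure whose density lies in $L^s(K^r)$ for all $1\le s<\infty$. For every $N$ and $p$, this applies to the map sending an $N\times N$ matrix to its characteristic polynomial.
\end{corollary}

By Fedder's criterion \cite{Fedder}, the hypotheses hold when the geometric fibres of $\phi$ are $F$-pure complete intersections of codimension $r$. The statement about characteristic polynomials arose in the work of Aizenbud, Gourevitch, Kazhdan and Sayag on Harish-Chandra's integrability theorem. They proved it for $p>N/2$, and for all $p$ assuming resolution of singularities \cite{AGKS}.

Our method resembles the elementary treatment of local exponential sums in two variables by Fraser and Wright \cite{FW}. The algorithm of Ikromov and M\"uller \cite{IM} for finding adapted coordinates need not terminate. The key idea in \cite{FW} is that this does not matter: a finite stage gives algebraic coordinates, defined over the ground field, which are good enough for the estimate, and the rest is done with sublevel set bounds and Hensel's lemma. Our argument has a similar shape, in any dimension. A divergent integral singles out a valuation. We do not know how to find coordinates adapted to it, but a sublevel set bound shows that it has {\it nearly} adapted coordinates over $K$, and Hensel's lemma shows that these suffice.

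The difficulty special to characteristic $p$ is that nearly adapted coordinates only control first derivatives, and these do not determine the Taylor coefficients of order $p$ or more. We recover the higher coefficients by extracting $p$th roots, which is possible because the valuation is a limit of points defined over $K$.

Several ideas are borrowed. The height $A(v)$ defined below is the logarithmic form of Temkin's K\"ahler seminorm \cite{Temkin}; a related log discrepancy in characteristic $p$ was studied by Canton \cite{Canton}. The use of compact spaces of valuations to detect non-integrability goes back to \cite{BFJ} and \cite{JM} in the complex setting. Controlling a radius of convergence by descent along Frobenius is familiar from $p$-adic differential equations \cite{CD}.

\subsection*{Notation} We write $A\lesssim B$ when $A\le CB$, where $C$ may depend on $K$ and on the varieties, functions and exponents under discussion, but not on the scale parameters. The Haar measure of $T\subset K^n$ is $|T|$, with $|\OO^n|=1$. For $a\in{\mathbb N}^n$ we put $|a|=a_1+\cdots+a_n$. Every valuation takes the value $+\infty$ at $0$.

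\section{Outline of the paper}

Section \ref{definitions} contains the definitions and the two measure estimates that we need. In Section \ref{reduction} we reduce Theorem \ref{main} to two statements about valuations, and in Section \ref{corollaries} we derive the corollaries. The first statement, proved in Section \ref{proof-valuation}, turns a divergent integral into a valuation of small height. The second, proved in Section \ref{proof-divisor}, turns this valuation into a divisor of small log discrepancy. It relies on a convergence result for algebraic power series, which we deduce from Hensel's lemma in Section \ref{hensel}.

\section{Definitions and preliminaries}\label{definitions}

We write $L=K(X)$ and $\Lb=\Kb(X)=L\otimes_K\Kb$ for the function fields, and we fix an embedding $X\subset{\mathbb A}^N$ with coordinates $x_1,\ldots,x_N$.

\subsection*{The field $K$} We have $|a|=q^{-\ord a}$. Every element of $K$ can be written as $\sum_{j<p}t^ja_j^p$ with $a_j\in K$. The terms of this sum have different orders modulo $p$, and so
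\begin{equation}\label{p-basis}
\ord\Bigl(\sum_{j=0}^{p-1}t^ja_j^p\Bigr) \ = \ \min_j\,(j+p\ord a_j).
\end{equation}

\subsection*{Volume forms and coordinate systems} The set $U(K)$ is a $K$-analytic manifold, and a rational $n$-form $\alpha$ defines a measure $|\alpha|$ on it; see \cite{Weil}, Chapter 2. The points of a proper closed subvariety form a null set. We write $\mu=|\omega|$.

A {\it coordinate system} is a tuple $h=(h_1,\ldots,h_n)$ in $L^\times$ such that $dh:=dh_1\wedge\cdots\wedge dh_n\ne0$. In this case $L$ is a finite separable extension of $K(h)$. Hence, off a proper closed subvariety, $h$ is \'etale with fibres of bounded size, and the change of variables formula gives
\begin{equation}\label{area}
\int_{U(K)}\Psi(h(x))\,|dh| \ \lesssim \ \int_{K^n}\Psi(y)\,dy
\end{equation}
for all measurable $\Psi\ge0$. We put $\dlog h=dh/(h_1\cdots h_n)$.

\subsection*{A sublevel set bound} If $G$ is a nonzero polynomial on $K^n$, then for some $\kappa>0$,
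\begin{equation}\label{crude}
|\{y\in T:|G(y)|\le\epsilon\}| \ \lesssim \ \epsilon^\kappa
\end{equation}
on any fixed bounded set $T$. Indeed, in one variable, with degree $d\ge1$ and leading coefficient $\lambda$, the set lies within $(\epsilon/|\lambda|)^{1/d}$ of the roots. In several variables one splits according to whether the leading coefficient in $y_n$ is smaller than $\epsilon^{1/2}$ and uses induction.

\begin{lemma}\label{sublevel}
Let $B\subset X(K)$ be compact and let $g\in K[X]$ be nonzero. Then there are $C,\kappa>0$ such that for all $m\ge0$ and $\epsilon>0$,
\[
\mu\{x\in B: |\fa(x)|=q^{-m},\ |g(x)|\le\epsilon\} \ \lesssim \ q^{Cm}\epsilon^\kappa.
\]
\end{lemma}

\begin{proof}
On the smooth affine variety $\{f_i\ne0\}$, the $n$-forms are generated by the forms $dx_I$, where $x_I$ runs over the $n$-tuples of coordinates. Thus $\omega=f_i^{-C}\sum_Ig_I\,dx_I$ with $g_I\in K[X]$, and so $|\omega|\lesssim q^{Cm}\sum_I|dx_I|$ on the set in question. If $dx_I\neq0$, then $g$ satisfies a polynomial equation over $K[x_I]$ with nonzero constant term $G_I(x_I)$. This term is divisible by $g$ in $K[X]$, so $|G_I(x_I)|\lesssim|g|$ on $B$. Now apply \eqref{area} with $h=x_I$, followed by \eqref{crude}.
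\end{proof}

\subsection*{The log canonical threshold} A {\it divisor over $X$} is a prime divisor $E$ on a normal variety which is proper and birational over $X_{\Kb}$. Its {\it centre} is its image in $X_{\Kb}$. Since $\Kb$ is perfect, the model and $E$ are both smooth at a general point of $E$. The {\it log discrepancy} is $A_\omega(E)=1+\ord_E\omega$. Choose a uniformiser $z_1$ of $\ord_E$ and units $z_2,\ldots,z_n$ whose residues form a separating transcendence basis of $\Kb(E)$. Then
\begin{equation}\label{discrepancy}
A_\omega(E) \ = \ \ord_E(\omega/\dlog z).
\end{equation}
We define
\[
\lct_{x_0}(\omega,\fa) \ := \ \inf_E\ \frac{A_\omega(E)}{\ord_E\fa},
\]
where $E$ runs over the divisors over $X$ with $\ord_E\fa>0$ whose centre contains $x_0$. When $X={\mathbb A}^n$ and $\omega=dx_1\wedge\cdots\wedge dx_n$, we write $\lct(\fa)$ for the same infimum with no condition on the centre.

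We will use Zariski's theorem that a nontrivial discrete valuation of $\Lb/\Kb$, which is nonnegative on $\Kb[X]$ and whose residue field has transcendence degree $n-1$ over $\Kb$, is a multiple of $\ord_E$ for some divisor $E$ over $X$; see \cite{KM}, Lemma 2.45.

\subsection*{Valuations, heights and adapted coordinates} A valuation $v:L^\times\to{\mathbb R}$ is {\it admissible} if

(i) $v\ge0$ on $K[X]$, and $v(g)=0$ whenever $g\in K[X]$ and $g(x_0)\ne0$;

(ii) $\min_iv(f_i)=1$; and

(iii) $v(\sum_{j<p}t^jg_j^p)=p\min_jv(g_j)$ for all $g_0,\ldots,g_{p-1}\in L$.

\noindent By (i), $v$ is trivial on $K$. We define the {\it height} of $v$ as
\[
A(v) \ := \ \sup_h\ v(\omega/\dlog h),
\]
the supremum being over all coordinate systems. If $A(v)<\infty$ and $\eta>0$, we say that $h$ is {\it $\eta$-adapted} to $v$ when $v(\omega/\dlog h)\ge A(v)-\eta$. Such systems exist for every $\eta>0$. We never need the supremum to be attained.

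\section{A reduction of Theorem \ref{main} to two results on valuations}\label{reduction}

The analytic half of the argument is the following.

\begin{theorem}\label{valuation}
Let $s\in{\mathbb R}$ and suppose that the integral in \eqref{main-integral} diverges for every neighbourhood $B$ of $x_0$. Then there is an admissible valuation $v$ with $A(v)\le s$.
\end{theorem}

The algebraic half is where a resolution of singularities would normally be used.

\begin{theorem}\label{divisor}
Every admissible valuation $v$ satisfies $A(v)\ge\lct_{x_0}(\omega,\fa)$.
\end{theorem}

These are proved in Sections \ref{proof-valuation} and \ref{proof-divisor}. Together they say that divergence on every neighbourhood forces $s\ge\lct_{x_0}(\omega,\fa)$, which is part (a) of Theorem \ref{main}.

For part (b), choose a divisor $E$ whose centre contains $x_0$, with $\ord_E\fa>0$ and $A_\omega(E)<s\ord_E\fa$. Let $E^\circ\subset E$ be a dense open set along which the model and $E$ are smooth, and near which both $\fa$ and the divisor of $\omega$ are given by multiples of $E$. Pick a point $y_0\in E$ above $x_0$. If $n\ge2$, pick also an irreducible curve in $E$ which passes through $y_0$ and meets $E^\circ$. Let $K'$ be a finite extension over which all of this is defined, together with the normalisation of the curve and a point of it above $y_0$. This point is a limit of other $K'$-points of the normalisation. Hence every neighbourhood of $x_0$ contains the image of a $K'$-point of $E^\circ$. (When $n=1$, $y_0$ is itself such a point.) In local coordinates there with $E=\{y_1=0\}$, the integrand is a constant multiple of
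\[
|y_1|^{A_\omega(E)-1-s\ord_E\fa}\,dy,
\]
which is not integrable. This proves (b).

\section{Proofs of the corollaries}\label{corollaries}

Corollary \ref{congruences} follows from Theorem \ref{main} by the compactness of $\OO^n$ and Chebyshev's inequality. For the other two we use the following standard fact.

\begin{lemma}[\cite{Fedder}, \cite{HW}]\label{F-pure}
Let $R$ be the local ring of $X_{\Kb}$ at a closed point $z$, with maximal ideal $\mathfrak m$. Suppose that $R$ is normal and Gorenstein and that $\omega$ generates its canonical module. Let $f\in R$ and $Q=p^e>1$, and suppose that there is an additive map $\theta:R\to R$ with $\theta(a^Qb)=a\theta(b)$ and $\theta(f)=1$. Then
\[
\ord_Ef \ \le \ (Q-1)A_\omega(E)
\]
for every divisor $E$ whose centre contains $z$. If $R$ is regular and $Q=p$, such a map exists precisely when $f\notin\mathfrak m^{[p]}=(a^p:a\in\mathfrak m)$.
\end{lemma}

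The inequality is the usual proof that $F$-pure pairs are log canonical. By duality $\theta(b)={\mathcal C}^e(ab\,\omega)/\omega$ for some $a\in R$, where ${\mathcal C}$ is the Cartier operator, and $A_{{\mathcal C}\alpha}(E)\ge A_\alpha(E)/p$ for every form $\alpha$. Hence $QA_\omega(E)\ge\ord_Ef+A_\omega(E)$.

\subsection*{Proof of Corollary \ref{volume}} Take $\fa=(f)$, where $f\ne0$ vanishes on the singular locus. By the definition of strong $F$-regularity, a map $\theta$ as in Lemma \ref{F-pure} exists for some $Q$. Thus $\lct_{x_0}(\omega,\fa)\ge1/(Q-1)>0$ for every $x_0$, and we apply Theorem \ref{main} with $s=0$. The smooth points where $f$ vanishes form a null set.

\subsection*{Proof of Corollary \ref{push}} After rescaling, we may assume that the ball is $\OO^n$ and that $\phi$ has coefficients in $\OO$. Fix an integer $k>s$. Let $\fa_k$ be the ideal on $({\mathbb A}^n)^k$ generated by the $(k-1)r$ polynomials
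\[
\phi_l(x^{(i)})-\phi_l(x^{(1)}), \qquad 2\le i\le k, \quad 1\le l\le r,
\]
and let $P$ be their product. Take a point $z$ of $V(\fa_k)$ over $\Kb$. If we freeze $x^{(1)}=z^{(1)}$, then $P^{p-1}$ becomes a product of polynomials \eqref{fedder} in separate sets of variables. Hence $P^{p-1}\notin\mathfrak m_z^{[p]}$. By Lemma \ref{F-pure}, every $E$ with $\ord_E\fa_k>0$ satisfies
\[
(k-1)r\ord_E\fa_k \ \le \ \ord_EP \ \le \ A_\omega(E),
\]
so that $\lct(\fa_k)\ge(k-1)r$. Set $\rho_m(y)=q^{mr}|\{x\in\OO^n:|\phi(x)-y|\le q^{-m}\}|$. Then \eqref{sublevel-lct} gives, for every $\epsilon>0$,
\begin{equation}\label{averages}
\int_{K^r}\rho_m(y)^k\,dy \ = \ q^{mr(k-1)}\bigl|\{x\in\OO^{nk}:|\fa_k(x)|\le q^{-m}\}\bigr| \ \lesssim \ q^{\epsilon m}.
\end{equation}

Let $T_j$ be the set of $x\in\OO^n$ at which the largest $r\times r$ minor of $D\phi$ has absolute value $q^{-j}$. By \eqref{crude}, these sets cover $\OO^n$ up to a null set and $|T_j|\lesssim q^{-\kappa j}$. If $x\in T_j$, then $x+t^{j+1}\OO^n\subset T_j$. Write $D\phi(x)=SM$, where $S$ and $M$ have entries in $\OO$, $S$ is square with $\ord\det S=j$, and $M$ has rank $r$ modulo $t$. Then
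\[
\phi(x+t^{j+1}y) \ = \ \phi(x)+t^{j+1}S\bigl(My+t\,G(y)\bigr)
\]
for a polynomial map $G$ over $\OO$. By Hensel's lemma, $\phi$ sends the Haar measure on this ball to a uniform measure on a coset of $t^{j+1}S\OO^r$, a lattice which contains $t^{2j+1}\OO^r$. Therefore the image of the Haar measure on $T_j$ has a density $\sigma_j$ which is constant on balls of radius $q^{-2j-1}$, and so $\sigma_j\le\rho_{2j+1}$.

We now have $\|\sigma_j\|_1\lesssim q^{-\kappa j}$ and, by \eqref{averages}, $\|\sigma_j\|_k\lesssim q^{\epsilon j}$. Since $s<k$, H\"older's inequality shows that $\sum_j\|\sigma_j\|_s<\infty$ once $\epsilon$ is small enough. This proves the first assertion.

For the characteristic polynomial we may take $\phi_l$ to be the sum of the principal $l\times l$ minors of the matrix $(x_{ij})$, $1\le l\le N$. The Jacobian has full rank at a companion matrix. We use antidiagonal monomials, as is common in Frobenius splitting \cite{Knutson}. Give $x_{ij}$ the weight $(i+j,\,ij)$ and order weights lexicographically. By the rearrangement inequality, the unique monomial of least weight in $\phi_l$ is $\prod_{i+j=l+1}x_{ij}$. Hence, when $z=0$, the monomial
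\[
\prod_{i+j\le N+1}u_{ij}^{\,p-1}
\]
occurs in \eqref{fedder} with coefficient $\pm1$. The polynomial \eqref{fedder} is homogeneous in $(z,u)$ of the same degree as this monomial, so the coefficient does not depend on $z$. This verifies the hypotheses.

\section{Proof of Theorem \ref{valuation}}\label{proof-valuation}

Let $B_k$ be the ball of radius $q^{-k}$ about $x_0$ in $X(K)$. Each shell $\{x\in B_k:|\fa(x)|=q^{-m}\}$ is a compact subset of $U(K)$ and so has finite measure. Since the integral over $B_k$ diverges, there is an $m_k\ge k$ such that the corresponding shell $S_k$ satisfies
\begin{equation}\label{shell}
\mu(S_k) \ \ge \ m_k^{-2}\,q^{-sm_k}.
\end{equation}

\subsection*{The choice of $v$} Consider the compact space ${\mathcal V}=[-\infty,\infty]^{L^\times}$. Each $x\in S_k$ defines a point $v_{k,x}\in{\mathcal V}$ by
\[
v_{k,x}(g) \ = \ \ord g(x)/m_k.
\]
For a given $g$, this makes sense and is finite outside a null set of $x$, on which we set $v_{k,x}(g)=0$. Call a basic open set ${\mathcal N}\subset{\mathcal V}$ {\it heavy} if
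\[
\limsup_{k\to\infty}\ \frac1{m_k}\log_q\mu\{x\in S_k:v_{k,x}\in{\mathcal N}\} \ \ge \ -s.
\]
By \eqref{shell}, ${\mathcal V}$ cannot be covered by finitely many sets which are not heavy. By compactness there is a point $v\in{\mathcal V}$ all of whose basic neighbourhoods are heavy. In particular,
\begin{itemize}
\item[($*$)] every neighbourhood of $v$ contains points $v_{k,x}$ with $k$ arbitrarily large and $x$ outside any prescribed null set.
\end{itemize}

\subsection*{The point $v$ is an admissible valuation} Let $g\in K[X]$ be nonzero. Since $g$ is bounded on $B_1$, ($*$) gives $v(g)\ge0$. By Lemma \ref{sublevel}, the set of $x\in S_k$ with $v_{k,x}(g)>M$ has measure $\lesssim q^{(C-\kappa M)m_k}$. For large $M$ this condition therefore defines a set which is not heavy, and so $v(g)<\infty$.

For any $g_1,g_2\in L^\times$ and almost every $x$ we have
\[
v_{k,x}(g_1g_2)=v_{k,x}(g_1)+v_{k,x}(g_2), \qquad v_{k,x}(g_1+g_2)\ge\min_iv_{k,x}(g_i).
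\]
Writing elements of $L^\times$ as quotients and using ($*$), we see first that $v$ is finite on $L^\times$ and then that it is a valuation.

If $g\in K[X]$ and $g(x_0)\ne0$, then $\ord g(x)=\ord g(x_0)$ on $B_k$ for large $k$, so $v(g)=0$. This gives (i). Property (ii) holds for $v_{k,x}$ and almost every $x\in S_k$ by the definition of $S_k$. Property (iii) holds for $v_{k,x}$ and almost every $x$ up to an error $p/m_k$, by \eqref{p-basis}. Both pass to $v$ by ($*$).

\subsection*{The height of $v$} Let $h$ be a coordinate system, let $J=\omega/\dlog h$ and let $\epsilon>0$. Consider the neighbourhood ${\mathcal N}$ of $v$ in which the values at $J,h_1,\ldots,h_n$ differ from those of $v$ by less than $\epsilon$. For almost every $x$ with $v_{k,x}\in{\mathcal N}$, we have $|J(x)|\le q^{-(v(J)-\epsilon)m_k}$, and each $\ord h_i(x)$ lies in a fixed set of at most $2\epsilon m_k+1$ integers. The measure $dy/|y|$ gives mass at most $1$ to each sphere in $K$. Since $\mu=|J|\,|\dlog h|$, the bound \eqref{area} yields
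\[
\mu\{x\in S_k:v_{k,x}\in{\mathcal N}\} \ \lesssim \ (2\epsilon m_k+1)^n\,q^{-(v(J)-\epsilon)m_k}.
\]
But ${\mathcal N}$ is heavy, so $v(J)\le s+\epsilon$. As $\epsilon$ and $h$ were arbitrary, $A(v)\le s$. This proves Theorem \ref{valuation}.

\section{Proof of Theorem \ref{divisor}}\label{proof-divisor}

We may assume that $A(v)<\infty$. Fix a rational $\eta>0$ and an $\eta$-adapted coordinate system $h$, and put
\[
J \ = \ \omega/\dlog h, \qquad \gamma \ = \ (np+2)\eta.
\]

\subsection*{Taylor expansions in nearly adapted coordinates} Since $L/K(h)$ is finite and separable, there is a unique $K$-algebra homomorphism
\[
\tau:L\to L[[u_1,\ldots,u_n]], \qquad \tau g \ = \ \sum_{a\in{\mathbb N}^n}(D_ag)\,u^a,
\]
with $D_0g=g$ and $\tau h_i=h_i(1+u_i)$. The coefficient of $u_i$ is the derivation $\delta_i=h_i\,\partial/\partial h_i$. The following estimate is the heart of the matter.

\begin{proposition}\label{taylor}
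For every $g\in L$ and $a\in{\mathbb N}^n$, we have $v(D_ag)\ge v(g)-np\eta|a|$.
\end{proposition}

\begin{proof}
We start with first derivatives. If $\delta_ig\ne0$, then replacing $h_i$ by $g$ gives a coordinate system $h'$ with $\dlog h'=(\delta_ig/g)\dlog h$. Hence
\[
v(J)+v(g)-v(\delta_ig) \ \le \ A(v) \ \le \ v(J)+\eta,
\]
and so for all $g\in L$,
\begin{equation}\label{first}
v(\delta_ig) \ \ge \ v(g)-\eta.
\end{equation}

By separability, $L$ is the compositum of $K(h)$ and $L^p$. Thus any $g\in L$ can be written as
\[
g \ = \ \sum_bh^bg_b, \qquad g_b \ = \ \sum_{j=0}^{p-1}t^jg_{b,j}^{\,p},
\]
where $b$ runs over $\{0,\ldots,p-1\}^n$ and $g_{b,j}\in L$. The derivation $\delta_i$ kills each $g_b$, so it multiplies $h^bg_b$ by $b_i$. It follows that
\[
h^bg_b \ = \ \prod_{i=1}^n\bigl(1-(\delta_i-b_i)^{p-1}\bigr)\,g.
\]
This operator is a polynomial in $\delta_1,\ldots,\delta_n$ of degree $n(p-1)$ with coefficients in ${\mathbb F}_p$. So \eqref{first} gives $v(h^bg_b)\ge v(g)-n(p-1)\eta$, and then property (iii) gives
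\begin{equation}\label{roots}
v(h^b)+p\,v(g_{b,j}) \ \ge \ v(g)-n(p-1)\eta
\end{equation}
for all $b$ and $j$.

We claim that
\begin{equation}\label{digits}
v(D_ag) \ \ge \ v(g)-n(p^e-1)\eta \qquad {\rm whenever} \ \ |a|<p^e.
\end{equation}
This is trivial for $e=0$. For $e\ge1$ we use the identity
\[
\tau g \ = \ \sum_{b,j}t^jh^b\prod_i(1+u_i)^{b_i}\sum_{a'}(D_{a'}g_{b,j})^p\,u^{pa'}.
\]
It shows that $D_ag$ is an ${\mathbb F}_p$-linear combination of the terms $t^jh^b(D_{a'}g_{b,j})^p$ with $|a'|\le|a|/p<p^{e-1}$. By induction and \eqref{roots}, each such term has valuation at least
\[
v(g)-n(p-1)\eta-pn(p^{e-1}-1)\eta \ = \ v(g)-n(p^e-1)\eta.
\]
This proves \eqref{digits}. For $a\neq0$, we take $e$ with $p^{e-1}\le|a|<p^e$, so that $p^e\le p|a|$.
\end{proof}

\subsection*{Passing to a discrete valuation} Any finite amount of information about $v$ can be imitated by a divisor.

\begin{lemma}\label{density}
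Let $\Sigma\subset L^\times$ be finite and let $\epsilon>0$. Then there is a positive rational multiple $v'$ of some $\ord_{E'}$, where $E'$ is a divisor over $X$ whose centre contains $x_0$, such that $|v'-v|<\epsilon$ on $\Sigma$.
\end{lemma}

\begin{proof}
Extend $v$ to $\Lb$ and choose $f$ among the $f_i$ with $v(f)=1$. For each $g\in\Sigma$ choose integers $a,b$ and $c>0$ with $a/c<v(g)<b/c$ and $(b-a)/c<\epsilon$. Let $R$ be the ring obtained from $\Kb[X]$ by adjoining all the elements $g^c/f^a$ and $f^b/g^c$. Then $v\ge0$ on $R$, and the prime ideal $\mathfrak p=\{v>0\}$ of $R$ contains $f$ and all the adjoined elements.

Let $E'$ be a component of the preimage of $V(\mathfrak p)$ in the normalised blow-up of $\mathfrak p$ which dominates $V(\mathfrak p)$. Then $\ord_{E'}$ is nonnegative on $R$ and positive exactly on $\mathfrak p$. Hence $v'=\ord_{E'}/\ord_{E'}f$ satisfies $a/c<v'(g)<b/c$ for each $g\in\Sigma$.

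By (i), the elements of $\mathfrak p\cap K[X]$ vanish at $x_0$. Since $\Kb[X]$ is integral over $K[X]$ and $x_0$ is a $K$-point, the going-up theorem shows that the same is true of $\mathfrak p\cap\Kb[X]$. So the centre of $E'$ contains $x_0$.
\end{proof}

For a valuation $v'$ of this kind and a series $c=\sum c_au^a\in\Lb[[u]]$, define
\[
\tv(c) \ := \ \inf_a\,\bigl(v'(c_a)+\gamma|a|\bigr).
\]
The series with $\tv(c)>-\infty$ form a ring ${\mathcal T}$. Since $v'$ is discrete and $\gamma$ is rational, the infimum is attained on ${\mathcal T}$, and Gauss's lemma shows that $\tv$ is a discrete valuation on ${\mathcal T}$ and on its fraction field.

Proposition \ref{taylor} bounds all the Taylor coefficients with respect to $v$, but only finitely many of these bounds can be handed on to $v'$. The next result says that finitely many are enough. It is proved in Section \ref{hensel}.

\begin{proposition}\label{convergence}
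For each $g\in L^\times$ there are a finite set $\Sigma_g\subset L^\times$ and $\epsilon_g>0$ with the following property. If $v'$ is as in Lemma \ref{density} and $|v'-v|<\epsilon_g$ on $\Sigma_g$, then
\[
\tv(\tau g/g-1) \ > \ 0.
\]
\end{proposition}

\subsection*{Construction of the divisor} Let $\Lambda$ consist of $J$, of $f_1,\ldots,f_\ell$, and of those $x_1,\ldots,x_N$ which are nonzero in $K[X]$. Let $0<\epsilon<1$ be smaller than $\epsilon_g$ for every $g\in\Lambda$, and apply Lemma \ref{density} to the union of $\Lambda$ and these sets $\Sigma_g$. Extend $\tau$ to $\Lb$ by $\Kb$-linearity.

By Proposition \ref{convergence}, $\tv(\tau x_i-x_i)>0$ for all $i$. Hence $\tau$ maps $\Kb[X]$ into ${\mathcal T}$, and $\tv(\tau g-g)>0$ for all $g\in\Kb[X]$. So
\[
w \ := \ \tv\circ\tau
\]
is a discrete valuation of $\Lb$, it is nonnegative on $\Kb[X]$, and it has the same centre as $v'$. Furthermore $w=v'$ on $\Lambda$, so that
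\begin{equation}\label{w-values}
w(J) \ < \ A(v)+\epsilon \qquad {\rm and} \qquad |w(\fa)-1| \ < \ \epsilon.
\end{equation}

Let $\tilde L$ be the subfield of the fraction field of ${\mathcal T}$ generated by $\Lb(u)$ and $\tau(\Lb)$. It is a finite extension of $\Lb(u)$, because $\tau h_i\in\Lb(u)$ for each $i$. The residue field of $\tv$ on $\Lb(u)$, and hence on $\tilde L$, has transcendence degree $2n-1$ over $\Kb$. Since $\tilde L$ has transcendence degree $n$ over $\tau(\Lb)$, the residue field of $w$ has transcendence degree at least $n-1$. As $w$ is nontrivial by \eqref{w-values}, Zariski's theorem gives
\[
w \ = \ \lambda\ord_E
\]
for some $\lambda>0$ and some divisor $E$ over $X$. Its centre contains $x_0$, and $\ord_E\fa>0$.

\subsection*{The log discrepancy} Choose $z=(z_1,\ldots,z_n)$ as in \eqref{discrepancy} and write $\dlog h=\Delta\dlog z$ with $\Delta\in\Lb^\times$. Then $\lambda A_\omega(E)=w(J)+w(\Delta)$.

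The derivations $\partial_i=u_i\,\partial/\partial u_i$ satisfy $\tv(\partial_ic)\ge\tv(c)$ on ${\mathcal T}$, and therefore on its fraction field. Evaluating both sides of $\dlog h=\Delta\dlog z$ on the derivations $\partial_1\circ\tau,\ldots,\partial_n\circ\tau$, we obtain
\[
\prod_{i=1}^n\frac{u_i}{1+u_i} \ = \ \tau(\Delta)\,\det\Bigl(\frac{\partial_i\tau z_j}{\tau z_j}\Bigr)_{i,j}.
\]
The left side has valuation $n\gamma$ and the determinant has nonnegative valuation. Hence $w(\Delta)\le n\gamma$, and by \eqref{w-values},
\[
\lct_{x_0}(\omega,\fa) \ \le \ \frac{A_\omega(E)}{\ord_E\fa} \ \le \ \frac{A(v)+\epsilon+n\gamma}{w(\fa)}.
\]
Letting $\epsilon\to0$ gives $\lct_{x_0}(\omega,\fa)\le A(v)+n(np+2)\eta$. Since $\eta$ was arbitrary, Theorem \ref{divisor} follows.

\section{Hensel's lemma and the proof of Proposition \ref{convergence}}\label{hensel}

Since $g$ is separable over $K(h)$, there is a polynomial $G\in K[h_1,\ldots,h_n,Y]$ with
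\[
G(h,g)=0 \qquad {\rm and} \qquad g':=\partial_YG(h,g)\ne0.
\]
Set
\[
H(u,Y) \ := \ \frac{G\bigl(h_1(1+u_1),\ldots,h_n(1+u_n),\,gY\bigr)}{g\,g'} \ \in \ L[u,Y].
\]
Applying $\tau$ to the two relations above, we see that $Y_*=\tau g/g$ satisfies
\begin{equation}\label{H}
H(u,Y_*)=0, \qquad \partial_YH(u,Y_*)=\tau g'/g'.
\end{equation}
Choose $M>0$ so that $v>-M$ on all the coefficients of $H$, and then an integer $r$ with $\eta r>2M$. Let $\Sigma_g$ consist of the nonzero coefficients of $H$ and the nonzero elements among $D_ag/g$ and $D_ag'/g'$ with $1\le|a|\le r$.

By Proposition \ref{taylor}, $v(D_ag/g)+\gamma|a|\ge2\eta|a|$, and likewise for $g'$. Hence if $\epsilon_g$ is small enough, then $v'>-M$ on the coefficients of $H$ and
\begin{equation}\label{finite}
\min\bigl(v'(D_ag/g),\,v'(D_ag'/g')\bigr)+\gamma|a| \ \ge \ \eta|a|, \qquad |a|\le r.
\end{equation}

Let $Y_r$ be the sum of the terms of $Y_*$ of degree at most $r$. By \eqref{finite}, $\tv(Y_r-1)\ge\eta$. Expand
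\[
H(u,Y_r+Z) \ = \ \sum_{k\ge0}H_k(u)Z^k.
\]
By \eqref{finite} and the inequality $\gamma\ge\eta$, every term $c\,u^a$ of every $H_k$ satisfies
\[
v'(c)+\gamma|a| \ \ge \ -M+\eta|a|.
\]
Put $M'=\eta r-M>M$. By \eqref{H}, the polynomial $H_0$ has no terms of degree at most $r$, while $H_1$ agrees with $\tau g'/g'$ up to degree $r$. Using \eqref{finite} once more for the terms of $H_1$ of low degree, we conclude that
\[
\tv(H_0)\ge M', \qquad \tv(H_1-1)>0, \qquad \tv(H_k)\ge-M \quad (k\ge2).
\]
Moreover $H_1$ has constant term $1$, so it is invertible in ${\mathcal T}$ and $\tv(H_1^{-1})=0$.

Now consider the map
\[
Z \ \mapsto \ -H_1^{-1}\Bigl(H_0+\sum_{k\ge2}H_kZ^k\Bigr)
\]
on the ideal $(u)$ of $\Lb[[u]]$. It is a contraction for the $u$-adic metric, so it has a unique fixed point. By \eqref{H}, this fixed point is $Y_*-Y_r$. Since $2M'-M\ge M'$, the map preserves the nonempty, $u$-adically closed set $\{Z\in(u):\tv(Z)\ge M'\}$, which must therefore contain the fixed point. Thus
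\[
\tv(Y_*-1) \ \ge \ \min(\eta,M') \ > \ 0.
\]
This proves Proposition \ref{convergence}, and with it Theorem \ref{main}.

\end{document}
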